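\documentclass[11pt]{article}
\usepackage{fullpage}
\usepackage{times}
\usepackage{amsmath}
\usepackage{amssymb}
\newcommand{\qed}{\hspace*{\fill}$\blacksquare$}
\newcommand{\expect}{\mathbf{E}}
\newcommand{\prob}{\mathbf{Pr}}
\newcommand{\poly}{\mathrm{poly}}
\newcommand{\eps}{\varepsilon}
\newcommand{\En}{\mathcal{E}}
\newcommand{\head}[1]{\medskip\noindent{\bf #1:}}
\newtheorem{theorem}{Theorem}
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{corollary}[theorem]{Corollary}
\newtheorem{remark}[theorem]{Remark}
\newenvironment{proof}{\noindent{\bf Proof:}}{\qed\par\medskip}
\newenvironment{proofof}[1]{\noindent{\bf Proof of #1:}}{\qed\par\medskip}

\begin{document}

\title{\Large Perfect Matchings in $\Theta(n\log(2n/d))$ Time in Regular Bipartite Graphs}
\author{Claude}
\date{Autonomous unpublished manuscript}
\maketitle

\begin{abstract}
We study the time needed to find a perfect matching in a simple $d$-regular
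bipartite graph on $2n$ vertices, given by adjacency arrays. The best known
bounds are $O(nd)$ (Cole, Ost and Schirra) and $O(n\log n)$ in expectation
(Goel, Kapralov and Khanna).

We give an algorithm with expected running time $O(n\log(2n/d))$, which is
$O(n)$ on dense graphs. We then prove that this is optimal for every
$d\ge(\log n)^{C\log\log n}$, where $C$ is a constant, even among algorithms
that succeed only with probability $1/2$. In particular, the complexity of the
problem as a function of $n$ alone is $\Theta(n\log n)$. The algorithm also
edge-colors a regular bipartite graph with $m$ edges in $O(m\log(2n/d))$
expected time.
\end{abstract}

\section{Introduction}

Let $G=(P,Q,E)$ be a bipartite graph with $|P|=|Q|=n$ in which all degrees
equal $d$, and let $m=nd$. Graphs are simple unless we call them multigraphs.
By Hall's theorem $G$ has a perfect matching, and computing one is a basic step
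in edge coloring, scheduling and switch routing.

The algorithm of Hopcroft and Karp~\cite{hk}, which does not use regularity,
takes $O(m\sqrt n)$ time. Gabow and Kariv~\cite{gk} obtained $O(m)$ when $d$ is
a power of two, and Cole, Ost and Schirra~\cite{cos} obtained $O(m)$ for all
$d$. Goel, Kapralov and Khanna showed that most of the graph need not be read.
After two algorithms based on sampling~\cite{gkk1,gkk2}, they proved that
augmenting along alternating random walks finds a perfect matching in
$O(n\log n)$ expected time~\cite{gkk3}. This has remained the best bound for
$d\ge\log n$; Dani, Hayes and Pettie~\cite{dhp} give a recent account. Dani and
Hayes~\cite{dh} extended the method to nearly perfect matchings in nonbipartite
regular graphs, and Nenadov, Steger and Su~\cite{nss} reached $O(n)$ time on
random graphs.

Less is known about lower bounds. Deterministic algorithms need $\Omega(nd)$
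time for $d<n/8$~\cite{gkk3}, and non-adaptive uniform sampling needs
$\tilde\Omega(\min\{nd,n^2/d\})$ edges~\cite{gkk1}. The journal version
of~\cite{gkk3} shows that no algorithm for multigraphs finishes in $o(n\log n)$
time \emph{with high probability}. That is a statement about the tail of the
running time. We know of no earlier superlinear lower bound on the expected
time.

As in these papers, each vertex on either side has an array listing its
neighbors in arbitrary order. Reading an entry or drawing a random index takes
constant time. Logarithms are binary.

\subsection{Our Results and Techniques}

Our first result is a faster algorithm.

\begin{theorem}\label{thm:main}
A perfect matching in a simple $d$-regular bipartite graph on $2n$ vertices,
given by adjacency arrays, can be found in $O(n\log(2n/d))$ expected time.
\end{theorem}

The walk of~\cite{gkk3} halves the number of unmatched vertices in $O(n)$ time.
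We use it only for the first and the last $O(\log(2n/d))$ halvings. A martingale
argument shows that the first halvings leave the unmatched vertices almost
balanced across any fixed cut. We can therefore sort them into balanced groups
whose members are close in a resistance metric, and match each group by short
walks. As in~\cite{nss}, the walks aim at a sample of the neighbors of the
unmatched vertices.

Theorem~\ref{thm:main} improves on $O(n\log n)$ when $d=n^{1-o(1)}$. Our second
result shows that no further improvement is possible, except perhaps for very
small degrees.

\begin{theorem}\label{thm:lb}
There is a constant $\gamma>0$ with the following property. Let $1\le d\le n$.
A randomized algorithm that finds a perfect matching with probability at least
$1/2$ in every simple $d$-regular bipartite graph on $2n$ vertices takes
expected time
\[
\Omega\Bigl(n\cdot\min\bigl\{\log(2n/d),\,2^{\gamma\sqrt{\log d}}\bigr\}\Bigr)
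\]
on some such graph.
\end{theorem}

The proof composes a hard distribution with itself, so that the cost per vertex
doubles while the size is roughly squared. It borrows two ingredients from
earlier constructions: long parallel chains of thin cuts~\cite{gkk1}, and
necessary edges hidden among dense blocks~\cite{gkk3}. Together the theorems
determine the complexity.

\begin{corollary}
There is a constant $C$ such that, for $(\log n)^{C\log\log n}\le d\le n$, the
optimal expected time for finding a perfect matching is $\Theta(n\log(2n/d))$.
\end{corollary}

For smaller $d$ we do not close the gap between Theorem~\ref{thm:lb} and the
upper bound $O(n\min\{d,\log n\})$. Finally, for dense graphs we improve the
$O(m\log d)$ edge coloring bound of~\cite{cos}.

\begin{corollary}\label{cor:color}
A simple $d$-regular bipartite graph can be decomposed into $d$ perfect
matchings in $O(m\log(2n/d))$ expected time.
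\end{corollary}

\subsection{Organization}

In Section~\ref{sec:alg} we describe the algorithm and prove
Theorem~\ref{thm:main} and Corollary~\ref{cor:color}. Section~\ref{sec:lb}
proves Theorem~\ref{thm:lb}. The two sections are independent, and each has its
own notation.

\section{Matchings in Simple $d$-Regular Bipartite Graphs}\label{sec:alg}

We first establish the properties of the alternating walk that we need, then
state the algorithm, and then bound its running time. Let $r=2n/d\ge2$. We write
$\poly(r)$ for $r^{O(1)}$, and set $R=r^C$ for a large integer constant $C$. The
exponents hidden in $\poly(r)$ do not depend on $C$. The neighborhood of $v$ is
$N(v)$.

\subsection{The Alternating Walk}

Let $M$ be a matching, and write $M(v)$ for the mate of $v$. The unmatched
vertices of $P$ are \emph{sources}, and those of $Q$ are \emph{sinks}. The
\emph{walk} from a source $p_0$ chooses $q_t$ uniformly from $N(p_{t-1})$ for
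$t=1,2,\dots$. It stops if $q_t$ is a sink, and otherwise sets $p_t=M(q_t)$.
A \emph{plain augmentation} runs the walk from a uniformly random source, erases
its loops, and augments $M$ along the resulting path. This is essentially the
step of~\cite{gkk3}, and the next lemma is a form of their hitting time bound.

\begin{lemma}\label{lm:plain}
If there are $k$ sources, a plain augmentation visits each vertex of $P$ at most
$1/k$ times in expectation, and it ends at a uniformly random sink.
\end{lemma}
\begin{proof}
Let $g_t(p)$ be the expected number of visits to $p$ up to time $t$. It equals
$1/k$ at a source. For matched $p$ we have $g_0(p)=0$, and $g_{t+1}(p)$ is the
average of $g_t$ over $N(M(p))$. By induction $g_t\le1/k$. So the walk stops
almost surely, and it stops at each of the $k$ sinks with probability at most
$1/k$, hence exactly $1/k$.
\end{proof}

A plain augmentation thus takes $O(n/k)$ expected time. If $n<R^3$, plain
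augmentations alone prove Theorem~\ref{thm:main}, so we assume $n\ge R^3$.

\begin{lemma}\label{lm:balance}
Fix a vertex set $S$ with $dw$ edges leaving it. Starting from $M=\emptyset$,
perform plain augmentations until $k_0=\lfloor n/R\rfloor$ sources remain. Let
$\Delta(S)$ be the number of sources in $S$ minus the number of sinks in $S$.
Then $\expect|\Delta(S)|\le w/R+O(\sqrt{w\log R})$.
\end{lemma}
\begin{proof}
Let $\Delta_k$ be the difference when $k$ sources remain. Regularity gives
$|\Delta_n|\le w$. If the next augmentation goes from $x$ to $y$, then
$\Delta_{k-1}=\Delta_k-\xi_k$, where $\xi_k=1_S(x)-1_S(y)$. Both $x$ and $y$ are
uniform, so $\xi_k$ has conditional mean $\Delta_k/k$. Hence $\Delta_k/k$ is a
martingale as $k$ decreases, with increments $(\Delta_k/k-\xi_k)/(k-1)$.

If $\xi_k\ne0$, the walk crosses the cut. By Lemma~\ref{lm:plain}, in expectation
it samples at most $w/k$ cut edges and follows each matched edge at most $1/k$
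times. Every matched edge was sampled earlier, so the expected number of matched
cut edges is at most $\sum_{j=k+1}^n w/j=O(w\log R)$. Thus
$\expect[\xi_k^2]=O(w\log R)/k$, and $\Delta_{k_0}/k_0$ has variance
$O(w\log R)/k_0^2$. Its mean is $\Delta_n/n$.
\end{proof}

Next we define the metric. Let $A$ be the adjacency matrix of $G$ divided by $d$.
For $f:P\cup Q\to\mathbb R$ put
\[
\En(f)=\frac1d\sum_{uv\in E}(f(u)-f(v))^2=\langle f,(I-A)f\rangle .
\]
Let $\rho(u,v)$ be the least $\rho\ge0$ such that
$n\,(Af(u)-Af(v))^2\le\rho\,\En(f)$ for all $f$, or $\infty$ if there is none.
Then $\sqrt\rho$ satisfies the triangle inequality. The following is a variant of
Foster's theorem on effective resistances~\cite{foster}.

\begin{lemma}\label{lm:foster}
The average of $\rho(u,v)$ over the edges $uv$ of $G$ is at most $r$.
\end{lemma}
\begin{proof}
Let $\phi_j$ be an orthonormal eigenbasis of $A$, with eigenvalues $\lambda_j$.
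Eigenvectors with $\lambda_j=1$ are constant on components. For an edge $uv$,
Cauchy--Schwarz therefore gives
$\rho(u,v)\le n\sum_{\lambda_j<1}\lambda_j^2(\phi_j(u)-\phi_j(v))^2/(1-\lambda_j)$.
Since $\En(\phi_j)=1-\lambda_j$, the sum over all edges is at most
$nd\operatorname{tr}A^2$. As $G$ is simple, $\operatorname{tr}A^2=r$.
\end{proof}

Short walks connect sources to nearby sinks. The proof applies the definition of
$\rho$ to a personalized PageRank vector (compare~\cite{acl}).

\begin{lemma}\label{lm:short}
Suppose there are $k$ sources. Let $x$ be a source, $y$ a sink, and
$\max\{2,64\rho(x,y)\}\le T\le d/(2k)$. Let $\tau\ge1$ be an independent
geometric variable with mean $T$. Then with probability at least $1/(4r)$, the
walk from $x$ has $p_\tau$ defined and adjacent to $y$.
\end{lemma}
\begin{proof}
Let $f(q)=\prob[q_\tau=q]$ for $q\in Q$ and $f(p)=\prob[p_\tau=p]$ for $p\in P$.
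Denote the two parts of $f$ by $f_Q$ and $f_P$, so that $\|f_P\|\le\|f_Q\|$.
Each step meets a sink with probability at most $k/d$. Hence
$\sum_qf(q)\ge1-Tk/d\ge1/2$, and $\|f_Q\|^2\ge1/(4n)$.

With $\alpha=1/T$ we have $f(q)=\alpha A_{xq}+(1-\alpha)Af(q)$. Put $a=Af(x)$ and
$J=\langle f_Q,Af_P\rangle$. Multiplying by $f(q)$ and summing gives
$\|f_Q\|^2=\alpha a+(1-\alpha)J$. Also
$\En(f)=\|f_P\|^2+\|f_Q\|^2-2J\le2(\|f_Q\|^2-J)$. Therefore
\[
\alpha a=\alpha\|f_Q\|^2+(1-\alpha)(\|f_Q\|^2-J)\ge\alpha\|f_Q\|^2+\En(f)/4 .
\]
So $a\ge1/(4n)$ and $\En(f)\le4a/T$. It follows that
$(a-Af(y))^2\le16a^2\rho(x,y)/T\le a^2/4$. The probability in question is
$d\cdot Af(y)\ge da/2\ge1/(4r)$.
\end{proof}

\subsection{The Algorithm}

A \emph{group} of size $s$ consists of $s$ sources and $s$ sinks. There will be
at most $\ell=2\lceil r\ln(200r)\rceil$ groups. The subroutine HALVE takes a group
of size $s$, sets $b=\lceil\sqrt{d/s}\,\rceil$, and lets each sink of the group
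\emph{mark} $b$ independent random neighbors. It then performs $\lceil s/2\rceil$
augmentations by calling the following procedure TRIAL$(T)$.
\begin{enumerate}
\item Choose a random remaining source of the group, and a geometric $\tau$ with
mean $T$. Run the walk up to $p=p_{\tau-1}$. Fail if it stops earlier.
\item Sample up to $b$ random neighbors $q$ of $p$, one at a time. If $q$ is
matched, \emph{inspect} $M(q)$: find the first remaining sink $y$ of the group,
in a fixed order, that marked it. If $y$ exists, extend the walk by $q,M(q),y$,
erase loops, augment, and return. Fail if no sample succeeds.
\end{enumerate}
Let $T_{\max}$ be the largest power of two not exceeding $d/(2(\ell+1)s)$. For
each augmentation, HALVE runs $\lceil512r\rceil$ trials with each of
$T=2,4,\dots,T_{\max}$ and then continues with $T_{\max}$, stopping at the first
success. Marks are kept in lists at the marked vertices, and marks of used sinks
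are deleted when met. An inspection thus takes constant amortized time.

The full algorithm is as follows.
\begin{description}
\item[Input:] The adjacency arrays of a simple $d$-regular bipartite graph $G$.
\item[Output:] A perfect matching in $G$.
\item[1.] Choose $\ell/2$ independent random \emph{centers} on each side. A vertex
$v$ adjacent to a center is \emph{covered}, and takes one such center as its label
$z(v)$. Restart if more than $d/2$ vertices are uncovered. Each uncovered vertex
samples neighbors until it finds a covered one, and copies its label.
\item[2.] Sample $n$ independent random edges. For distinct centers $i,j$, let
$N_{ij}$ count the samples whose ends are labeled $i$ and $j$. Compute a maximum
spanning tree of the complete graph on the centers with weights $N_{ij}$.
\item[3.] Starting from $M=\emptyset$, perform plain augmentations until
$\lfloor n/R\rfloor$ sources remain.
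\item[4.] Place each source and sink at its label. Pair sources with sinks
greedily from the leaves of the tree upward. Discard every pair separated by a
tree edge of weight less than $R^2$, and restart if more than $R^2$ pairs are
discarded. Group the other pairs by the label of their source, which we call the
center of the group.
\item[5.] While a largest group has size at least $R^2$, apply HALVE to it.
Restart if this step samples more than $d/(32r)$ neighbors in total.
\item[6.] Complete the matching by plain augmentations.
\end{description}

\subsection{Time Complexity}

We show that the groups are tight in the metric, and that Step 5 is then fast.

\begin{lemma}\label{lm:groups}
With probability at least $0.9$, Steps 1--4 do not restart, and the sum of
$\rho(v,z)$ over all groups, with $z$ the center and $v$ ranging over the members,
is at most $n/\sqrt R$.
\end{lemma}
\begin{proof}
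We use six events, each of failure probability at most $0.01$ by Markov's or
Chebyshev's inequality. A vertex is uncovered with probability at most
$(200r)^{-2}$, so we may assume that Step 1 does not restart.

Let $\sigma(v)=\rho(v,z(v))$. The sum of $\sigma$ over covered vertices is at most
the sum of $\rho$ over the edges at the centers. By Lemma~\ref{lm:foster} this has
expectation at most $\ell dr$. An uncovered $v$ picks each covered neighbor $u$
with probability at most $2/d$, and then $\sigma(v)\le2\rho(v,u)+2\sigma(u)$. So we
may assume $\sum_v\sigma(v)\le n\,\poly(r)$.

Since $\rho(z(u),z(v))\le3(\sigma(u)+\rho(u,v)+\sigma(v))$, we may also assume
$\sum_{ij}N_{ij}\rho(i,j)\le n\,\poly(r)$. Thus every tree edge $e$ with $N_e>0$
has $\rho(e)\le n\,\poly(r)/N_e$. Let $dw_{ij}$ be the number of edges with labels
$i,j$. Then $N_{ij}$ is binomial with mean $w_{ij}$, and we may assume
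$w_{ij}\le2N_{ij}+400\ell^2$ for all $i,j$. Let $S_e$ be the set of vertices whose
labels lie on one side of $e$. All pairs $i,j$ separated by $e$ have
$N_{ij}\le N_e$, so at most $d\,\poly(r)(N_e+1)$ edges leave $S_e$.

Step 3 is independent of Steps 1 and 2. By Lemma~\ref{lm:plain} it leaves each
vertex unmatched with probability at most $1/R$. So we may assume that the sum of
$\sigma$ over sources and sinks is at most $n\,\poly(r)/R$. By
Lemma~\ref{lm:balance} we may finally assume that, for all tree edges $e$,
\[
|\Delta(S_e)|\le\poly(r)\Bigl((N_e+1)/R+\sqrt{(N_e+1)\log R}\Bigr).
\]

The greedy pairing has exactly $|\Delta(S_e)|$ pairs separated by $e$. Hence at
most $\poly(r)R\sqrt{\log R}\le R^2$ pairs are discarded. Summing over the other
pairs $(x,y)$,
\[
\sum\rho(z(x),z(y))\le\ell\sum_{e:\,N_e\ge R^2}|\Delta(S_e)|\,\rho(e)
\le n\,\poly(r)\sqrt{\log R}/R .
\]
The lemma follows from $\rho(y,z(x))\le2\sigma(y)+2\rho(z(x),z(y))$ when $C$ is
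large.
\end{proof}

\begin{lemma}\label{lm:halve}
If the conclusion of Lemma~\ref{lm:groups} holds, then Step 5 restarts with
probability at most $0.1$.
\end{lemma}
\begin{proof}
Consider a call of HALVE on a group with size $s$ and center $z$. Throughout the
call there are at most $\ell s+R^2\le(\ell+1)s$ sources in $G$, and every trial
starts with at least $s/2$ sources and $s/2$ sinks in the group. Let $\omega$ be
the $\lceil s/4\rceil$-th largest value of $\rho(\cdot,z)$ among the original
members of the group. Then $\omega\le4n/(s\sqrt R)$, and so
$T^*=\max\{2,256\omega\}$ is at most $T_{\max}$. At least a quarter of the
remaining source--sink pairs $(x,y)$ have $\rho(x,y)\le4\omega$.

Consider a trial with $T\ge T^*$. Let $\varphi(p)$ be the probability that $M(q)$
exists and is adjacent to $y$, for a random $q\in N(p)$ and a random remaining sink
$y$ of the group. Set $\varphi=0$ if the walk stops early. By
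Lemma~\ref{lm:short}, $\expect[\varphi]\ge1/(16r)$.

Condition on the results of all inspections so far. The marks of the remaining
sinks are still independent. Each is uniform on a set of neighbors that includes
all uninspected ones. So an uninspected vertex adjacent to $j$ remaining sinks is
marked by one of them with probability at least $1-(1-1/d)^{bj}\ge bj/(2d)$, where
we used $bs\le d$. At most $d/(32r)$ vertices are inspected before a restart. Put
$\varphi'=\max\{0,\varphi-1/(32r)\}$. Each of the $b$ samples then succeeds with
conditional probability at least $bs\varphi'/(4d)\ge\varphi'/(4b)$. Counting a
restart as a success, the trial succeeds with probability at least
$\expect[\varphi']/8\ge1/(256r)$.

Each batch of $\lceil512r\rceil$ trials with $T\ge T^*$ therefore fails with
probability less than $1/4$. So one augmentation takes $O(r(T^*+b\log(n/s)))$
samples in expectation, and the call takes $O(r(s\omega+\sqrt{ds}\,\log(n/s)))$.

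The size of a group at least halves from one call to the next. Charging $s\omega$
to the members with ranks in $(s/8,s/4]$ shows that these terms sum to
$O(n/\sqrt R)$. The terms $\sqrt{ds}\,\log(n/s)$ sum to $O(n\log R/\sqrt R)$ for
each group. The expected number of samples is thus at most
$n\,\poly(r)\log R/\sqrt R$, which is below $d/(320r)$ for large $C$. Markov's
inequality finishes the proof.
\end{proof}

\begin{proofof}{Theorem~\ref{thm:main}}
Step 1 takes $O(\ell d+n)=O(n\log r)$ expected time. Steps 2, 4 and 5 take $O(n)$
time, and Step 3 takes $O(n\log R)$ expected time. By Lemmas~\ref{lm:groups}
and~\ref{lm:halve} the expected number of restarts is $O(1)$. Step 6 begins with
at most $(\ell+1)R^2$ sources, so it too takes $O(n\log R)=O(n\log r)$ expected
time.
\end{proofof}

\begin{proofof}{Corollary~\ref{cor:color}}
Link the two array entries of each edge, in $O(m)$ total time. A perfect matching
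can then be deleted in $O(n)$ time, by swapping its entries to the ends of the
arrays. Finding and deleting $d$ matchings takes
$\sum_{j\le d}O(n\log(2n/j))=O(m\log(2n/d))$ expected time.
\end{proofof}

\section{A Matching Lower Bound for Randomized Algorithms}\label{sec:lb}

We prove Theorem~\ref{thm:lb} by constructing hard multigraphs of small degree,
which we convert to simple $d$-regular graphs at the end.

\head{Overview}
Take an \emph{outer} multigraph from a hard distribution. Replace each of its
edges by a long chain of gadgets, each built from another sample of the same
distribution, with a few hidden edges linking consecutive gadgets. An algorithm
must solve nearly every gadget. It must also solve the outer multigraph, where
learning one edge now means traversing a chain. The work of traversal falls on a
tiny fraction of the gadgets, so the two costs add.

We repeat this step about $\log\log n$ times, so we cannot afford to lose a
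constant factor in it. The main difficulty is that the links disturb the degrees
inside a gadget, and a visible repair would show where the links are. We hide the
repair in a sparse random set of edges. These edges follow a hierarchy of
clusters, which keeps them from making the gadget easier. To carry this through
the induction, we let algorithms query the hierarchy.

\head{The game}
In a $D$-regular bipartite multigraph with $n$ vertices per side, each vertex has
$D$ numbered \emph{ports}. The $m=nD$ edges form a bijection from the
\emph{out-ports}, those of $P$, to the \emph{in-ports}, those of $Q$. We identify
an edge with its out-port. An \emph{instance} is such a multigraph together with a
laminar family of edge sets, called \emph{clusters}, that includes all singletons
and the whole edge set. Let $X(e,s)$ be the largest cluster that contains $e$ and
has size at most $s$.

A \emph{boundary vertex} of a cluster has edges both inside and outside it. An
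instance is \emph{$\beta$-tame} if every cluster has at most $2D$ boundary
vertices, and the parent of a cluster is at most $\beta$ times as large as the
cluster.

A \emph{strategy} makes two kinds of queries.
\begin{itemize}
\item A \emph{probe} of a port costs $1$. It returns the partner port and
\emph{joins} the two vertices.
\item A \emph{cluster query} $(e,s)$ costs $s$. It returns $X(e,s)$ and all
clusters inside it, and joins all vertices of $P$ that own a port of $X(e,s)$.
\end{itemize}
The joins generate a partition of the vertices. The strategy \emph{wins} if, when
it stops, every class has equally many vertices in $P$ and $Q$. For example,
probing a perfect matching wins. A distribution on instances with common $n$ and
$D$ is \emph{$(B,\delta)$-hard} if every strategy satisfies
\[
\expect[\text{cost}]\ge(\prob[\text{win}]-\delta)\,Bn .
\]
By linearity it suffices to check this for deterministic strategies. Below, all
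implied constants are absolute, and $\eps_0$ is a sufficiently small constant
power of $1/2$. The heart of the proof is the following lemma.

\begin{lemma}\label{lm:double}
Suppose there is a $(B,\delta)$-hard distribution on $\beta$-tame instances with
degree $D\ge2$ and $m$ edges, where $B\ge1$. Let $\eps\le\eps_0/B$ be a power of
$1/2$, let $h=\lceil\log m\rceil$, and let $W\ge\beta h^2/\eps$ be a power of two.
Then there is a $(2B,\delta+O(\eps))$-hard distribution on $\beta'$-tame instances
with degree $DW^{18}$ and $m'$ edges, where $m^2\le m'\le W^{35}m^2$ and
$\beta'=\max\{4\beta,O(\eps^{-1}\log m')\}$.
\end{lemma}

Fix these parameters, and put
\[
\mu=W^3,\qquad c=W^{16},\qquad K=W^{18},\qquad p=\mu/(Km).
\]
As $\eps_0$ is small, $e^{-W/2}$ is smaller than any fixed power of $1/(Wm)$ that we
meet. We use a standard concentration bound.

\begin{lemma}\label{lm:conc}
Let $\xi_1,\xi_2,\dots$ be an adapted sequence that always satisfies
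$\sum_j\xi_j^2\le W^{-4}/4$. With probability at least $1-2e^{-W}$, every $t$ has
$\bigl|\sum_{j\le t}\bigl(\ln(1+\xi_j)-\expect[\xi_j\mid\mathrm{past}]\bigr)\bigr|\le2/W$.
\end{lemma}
\begin{proof}
For $|u|\le1/2$ we have $e^{u-u^2}\le1+u\le e^u$. So for $\theta=\pm W^2$ the process
$\exp\sum_{j\le t}(\theta\xi_j-\theta\expect[\xi_j\mid\mathrm{past}]-\theta^2\xi_j^2)$
is a supermartingale. It ever exceeds $e^W$ with probability at most $e^{-W}$. Now
use $|\ln(1+\xi_j)-\xi_j|\le\xi_j^2$.
\end{proof}

\head{Random wirings}
Fix a $\beta$-tame instance and call its edges \emph{cells}. For $0\le\ell\le h$,
the sets $X(e,2^\ell)$ partition the cells. We call them the \emph{boxes} of level
$\ell$, and regard boxes of different levels as distinct. The boxes of level $0$
are the cells, and the only box of level $h$ is the \emph{root}. A box $X$ of level
$\ell$ has $2^\ell/\beta<|X|\le2^\ell$. Its \emph{children}, the boxes of level
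$\ell-1$ inside it, number at most $2\beta$.

A \emph{wiring} is a random multigraph on the same vertices, built as follows. Each
cell \emph{receives} $K\pm\sqrt c$ new out-ports at its end in $P$, and
$K\pm\sqrt c$ new in-ports at its end in $Q$. Every other box receives the ports
exported by its children. Each box \emph{exports} uniformly random subsets, of
prescribed sizes, of the out-ports and of the in-ports it receives. It matches the
rest by a uniformly random bijection, and it is the \emph{home} of the resulting
edges. The root exports nothing. For any other box $X$ of level $\ell$, both
prescribed sizes are $c|X|/2^\ell\pm\sqrt c$. The sizes must leave equally many
out-ports and in-ports to be matched in each box.

A probe of a wiring reveals an edge and its home. Let $A(X)$ and $a(X)$ be the
numbers of unrevealed out-ports that $X$ receives and exports. Define $A'(X)$ and
$a'(X)$ likewise for in-ports, and let $z(X)=A(X)-a(X)=A'(X)-a'(X)$. All
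configurations with the prescribed counts are equally likely. So, given the
answers, the unrevealed ports are distributed in the same way with the reduced
counts. In particular, a probe of a new out-port is answered by this rule, and
in-ports are symmetric.
\begin{quote}
$(*)$ The port climbs from its cell, and each box $X$ it reaches exports it with
probability $a(X)/A(X)$. The first box that keeps it is its home. From there
descend to a cell, moving from $X$ to its child $Y$ with probability $a'(Y)/A'(X)$.
The partner is a uniformly random unrevealed in-port of that cell.
\end{quote}

Initially all cells are \emph{live}. A cell \emph{dies} when $\eps K$ of its ports
have been revealed. In addition, whenever less than a $1/(2h)$ fraction of a box is
live, the whole box dies at once. The next lemma says that probing rarely finds
edges with a high home.

\begin{lemma}\label{lm:wiring}
Suppose a strategy makes $T$ probes of a wiring, where $T$ may be random.
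\begin{itemize}
\item[(a)] At most $4T/(\eps K)$ cells die.
\item[(b)] With probability at least $1-e^{-W/2}$, at all times every non-root box
$X$ with a live cell has $a(X),a'(X)\ge c/W$.
\item[(c)] Give weight $2^\ell$ to each revealed edge whose home has level
$\ell\ge1$. The expected total weight is $O(\eps)\expect[T]$.
\end{itemize}
\end{lemma}
\begin{proof}
(a) A probe reveals at most two ports, so the first rule kills at most
$2T/(\eps K)$ cells. On each level $1,\dots,h$, the boxes killed by the second rule
are disjoint and entirely dead. So that level accounts for at most a $1/(2h)$
fraction of all deaths.

(b) Let $X$ have level $\ell\ge1$, and let $e,e'\in X$. Let $Z$ be the conditional
expected number of unrevealed edges with home $X$, out-port at $e$ and in-port at
$e'$. If $X_j$ and $X'_j$ are the level-$j$ boxes of $e$ and $e'$, then
\begin{equation}\label{eq:Z}
Z=z(X)\prod_{j=1}^{\ell}\frac{a(X_{j-1})}{A(X_j)}\cdot\frac{a'(X'_{j-1})}{A'(X'_j)} .
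\end{equation}
Initially each fraction is the ratio of the sizes of its two boxes, up to a factor
$1\pm O(\beta/\sqrt c)$, and $z(X)=\Theta(c|X|/2^\ell)$. So the initial value is
$Z^0=\Theta(c/(2^\ell|X|))$.

Follow $Z$ up to and including the probe at which $e$ or $e'$ dies. Declare
\emph{failure}, and stop following all triples $(X,e,e')$, as soon as some followed
$Z$ leaves $[Z^0/2,2Z^0]$. Before failure, let $Y$ be a child of $X$ with a live
cell. Summing $Z$ over live $e\in Y$ and live $e'\in X$ gives
\[
a(Y),\ z(X)\ \ge\ \frac{|Y|}{2h}\cdot\frac{|X|}{2h}\cdot
\Omega\Bigl(\frac{c}{2^\ell|X|}\Bigr)=\Omega\Bigl(\frac{c}{\beta h^2}\Bigr)\ge\frac cW ,
\]
and likewise for $a'(Y)$. It remains to bound the probability of failure.

While $Z$ is followed, the $4\ell+1$ counters in~(\ref{eq:Z}) lie between $c/W$ and
$O(c)$ before each probe, and a probe lowers each by at most one. So the relative
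change $\xi_t$ of $Z$ at probe $t$ is $O(hW/c)$, and it is nonzero $O(hc)$ times.
Hence $\sum\xi_t^2=O(h^3W^2/c)\le W^{-4}/4$.

The sum of $Z$ and the number of revealed edges of the same kind is a martingale.
By symmetry among ports, probe $t$ reveals such an edge with probability
$\eta_tZ$. Here $\eta_t=1/A(e)$ for a new out-port of $e$, $\eta_t=1/A'(e')$ for a
new in-port of $e'$, and $\eta_t=0$ otherwise. Thus
$\expect[\xi_t\mid\mathrm{past}]=-\eta_t$. While both cells live we have
$\eta_t\le2/K$ and $\sum\eta_t\le4\eps$. Lemma~\ref{lm:conc} and a union bound show
that failure has probability at most $2hm^2e^{-W}\le e^{-W/2}$.

(c) We may assume that the strategy is deterministic and $T\ge1$. All edges together
weigh $O(hcm)$, so failure contributes negligibly. Fix a triple, and let $t_e$ count
the probes at $e$. The expected number of its edges revealed while it is followed is
at most $(4Z^0/K)\expect[t_e+t_{e'}]$. If $e$ or $e'$ dies without failure, the
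conditional expected number still unrevealed is at most $2Z^0$. For each cell and
each level, the sum of $2^\ell Z^0$ over the triples involving that cell is $O(c)$.
By (a), the expected weight is
$O(hc)\,\expect[T/K+4T/(\eps K)]=O(\eps)\expect[T]$.
\end{proof}

\begin{corollary}\label{cor:sim}
Suppose the port counts and export sizes of a box can be computed from its edges.
Then $T$ probes of a wiring can be simulated in the game on the underlying instance
at expected cost $(1+O(\eps))\expect[T]$, in such a way that the ends of every
revealed edge are joined.
\end{corollary}
\begin{proof}
Probe the underlying port to identify the cell, and apply $(*)$. Whenever the port
climbs to a box of level $\ell\ge1$, obtain that box by a cluster query of cost
$2^\ell$ and probe all its edges. The extra cost is at most four times the weight in
Lemma~\ref{lm:wiring}(c).
\end{proof}

\head{Gadgets}
To turn an instance into a \emph{gadget}, replace each port by $K$ ports. Choose
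independent uniformly random cells $x$ and $y$. Set aside $\mu$ random out-ports of
$x$ as the \emph{exit}, and $\mu$ random in-ports of $y$ as the \emph{entry}. Connect
the other ports by the wiring in which a non-root box $X$ of level $\ell$ exports
\[
\lceil c|X|/2^\ell\rceil-\mu1_X(x)\ \text{ out-ports}\qquad\text{and}\qquad
\lceil c|X|/2^\ell\rceil-\mu1_X(y)\ \text{ in-ports}.
\]
A probe of an exit port is a \emph{hit}. A random out-port is a hit with probability
$p$, and no strategy does noticeably better.

\begin{lemma}\label{lm:search}
There is $\lambda=(1+O(\eps))p$ with the following property. Suppose a strategy knows
the instance and the entry, and makes $T$ probes of the gadget, stopping at its first
hit or earlier. Then $\prob[\mathrm{hit}]\le\lambda\,\expect[T]$. The same holds with
entry and exit exchanged.
\end{lemma}
\begin{proof}
Assume that the strategy is deterministic, probes only new ports outside the entry,
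and has $T\ge1$. We may stop it after $1/(\eps p)$ probes, since
$\prob[T>1/(\eps p)]\le\eps p\,\expect[T]$.

The counters $\bar A(X)=A(X)+\mu1_X(x)$ and, for non-root boxes,
$\bar a(X)=a(X)+\mu1_X(x)$ are determined by the answers alone. We use them to define
an \emph{ideal} experiment. Choose $x$ uniformly. Generate answers independently of
$x$, by rule $(*)$ with $\bar A,\bar a$ in place of $A,a$ and with no exit ports set
aside. The root still exports nothing, and we stop if it has no in-port left.
Independently, declare each probe of an out-port of $x$ a hit with probability
$\mu/\bar A(x)$.

We first analyze the ideal experiment. Fix the sequence of answers that the strategy
receives in the absence of hits, and let $J\le1/(\eps p)$ be its length. Let $U$ be
the set of cells that are live at its end. The counting in Lemma~\ref{lm:wiring}(a)
shows that $\kappa=1-|U|/m$ satisfies $\kappa\le4pJ/(\eps\mu)\le4\eps^2pJ\le4\eps$.
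Let $S_j$ be the probability of no hit in the first $j$ probes, given $x\in U$. Cells
of $U$ have $\bar A\ge(1-\eps)K$, so Jensen's inequality gives
$S_j\ge e^{-\lambda_0j}$ for some $\lambda_0=(1+O(\eps))p$. Hence
\[
\Sigma:=\sum_{j=0}^{J-1}S_j\ \ge\ \frac{1-e^{-\lambda_0J}}{\lambda_0}\ \ge\ \frac{1-S_J}{\lambda_0}.
\]
The middle term is $\Omega(\eps J)$, so $\kappa=O(\eps p)\Sigma$. The probability of a
hit or of the death of $x$ is at most $1-S_J+\kappa$. If $T'$ counts the probes until
one of these events or the end, its mean is at least $(1-\kappa)\Sigma$. Averaging over
the answers,
\begin{equation}\label{eq:ideal}
\prob_{\rm ideal}[\text{hit, or $x$ dies}]\le(1+O(\eps))\,p\,\expect_{\rm ideal}[T'].
\end{equation}

We now compare the two experiments for a fixed $x$. In the real one, the exit is a
uniform subset of the unrevealed out-ports of $x$, so a probe is a hit with the same
probability as in the ideal one. Given no hit, let $1+\xi_t$ be the ratio of the real
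to the ideal probability of the $t$-th answer. The ratio for a whole history is
$\Lambda=\prod_t(1+\xi_t)$. End both experiments at a hit or at the death of $x$. Before
that, \emph{interrupt} them if $|\ln\Lambda|>2/W$, or if some non-root box $X\ni x$ has
$a(X)<c/W$.

Until then the same answers are possible in both experiments, so $\xi_t$ has ideal
conditional mean zero. Rule $(*)$ uses only boxes inside the home, so $\xi_t=0$ unless
the home contains $x$. If the home is the cell $x$, then $|\xi_t|=O(\mu/K)$, and this
happens at most $\eps K$ times. If it is a higher box containing $x$, then $O(h)$
counters differ by $\mu$, so $|\xi_t|=O(h\mu W/c)$, and this happens $O(hc)$ times.
Therefore
\[
\sum\xi_t^2=O(\mu^2/K+h^3\mu^2W^2/c)\le W^{-4}/4 .
\]
Up to and including an interruption, $\Lambda=1\pm O(\eps)$. The first kind of
interruption has ideal probability at most $2e^{-W}$, by Lemma~\ref{lm:conc}. The
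second has real probability at most $e^{-W/2}$, by Lemma~\ref{lm:wiring}(b). So
interruptions have probability $O(e^{-W/2})$ in both experiments. It follows that
\begin{align*}
\prob[\text{hit}]&\le(1+O(\eps))\,\prob_{\rm ideal}[\text{hit, or $x$ dies}]+O(e^{-W/2}),\\
\expect_{\rm ideal}[T']&\le(1+O(\eps))\,\expect[T]+O(e^{-W/2}/(\eps p)).
\end{align*}
Since $T\ge1$, the error terms are negligible, and~(\ref{eq:ideal}) gives the lemma.
\end{proof}

\head{The composition}
Put $F=K/\mu$, $L=1/\eps$ and $N=LFm$. Draw an instance from the given distribution.
Replace each edge by $F$ parallel edges, with a complete binary tree of clusters on
them. This is the \emph{outer} instance. Its distribution is still $(B,\delta)$-hard,
since each query to it can be answered by a query to the original that costs no more.

From independent samples, build a \emph{head} gadget for each outer out-port, a
\emph{tail} gadget for each outer in-port, and $N$ \emph{free} gadgets. Arrange the free
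gadgets uniformly at random into $Fm$ ordered lists, possibly empty, one for each outer
edge. Replace each outer port by $\mu$ ports, and each outer edge by its \emph{chain}:
\[
\text{out-port},\quad\text{its head},\quad\text{the gadgets of the list},\quad
\text{the tail of the in-port},\quad\text{in-port}.
\]
Consecutive members are connected by a \emph{link} of $\mu$ edges, which leaves a gadget
by its exit and enters a gadget by its entry. The result is $DK$-regular, with
$n'=n(1+(L+2)Fm)=(1+O(\eps))Nn$ vertices per side. This gives the bounds on $m'$ in
Lemma~\ref{lm:double}.

We define the clusters from the bottom up. Put a balanced binary tree on the $K$
out-ports of each cell of each gadget. In a head, the tree of the first cell also
includes the $\mu$ ports that replace its outer out-port. Above these trees use the
clusters of the gadget's instance. Then make each chain a cluster, and above the chains
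use the outer clusters.

The arrangement amounts to a uniformly random ordering of $N$ gadgets and $Fm-1$
separators, and the list lengths are exchangeable. A list has length at least $t$ with
probability $e^{-\Omega(t/L)}$. By the hypergeometric tail bound, $j$ given lists have
total length outside $[jL/2,2jL]$ with probability $e^{-\Omega(j)}$. So with probability
at least $1-\eps^2$ the arrangement is \emph{good}: every list has length at most
$L'=O(L\log(Fm))$, and every outer cluster with $j\ge F$ edges has total list length in
$[jL/2,2jL]$. Note that $L'<\mu$. The new distribution is the composition conditioned on
a good arrangement.

\medskip
\begin{proofof}{Lemma~\ref{lm:double}}
\emph{Tameness.} The ratio of a parent to its child is at most $3$ in the port trees and
at most $2\beta$ in the rest of a gadget. It is at most $L'+3$ if the child is a gadget
or comes from an outer cluster with fewer than $F$ edges. It is at most $4\beta$ for the
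other outer clusters.

A cluster in a port tree meets at most $4K\le2DK$ vertices. A union of chains has the
boundary of the corresponding outer cluster. Finally, consider the cluster arising from a
cluster $X$ of a gadget's instance. Each of its boundary vertices is a boundary vertex of
$X$, an end of one of the gadget's two links, or an end of a wiring edge with exactly one
port in a cell of $X$. The set $X$ is a union of at most $2\beta$ boxes, and each box
exports at most $2c$ ports. So there are at most $2D+4+8\beta c\le2DK$ boundary vertices.

\smallskip
\emph{Preparing the strategy.} Consider a deterministic strategy that wins with
probability $q$. We may assume that its expected cost is at most $2Bn'$. Stop it before
its cost exceeds $2Bn'/\eps$, and drop the conditioning on a good arrangement. This lowers
$q$ by $O(\eps)$ and raises the expected cost by $O(\eps Bn')$, both of which we can
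afford. Let $T$ be the cost.

The two end links of a chain connect members that are known to be adjacent. We ignore
them, and keep track of which other links are \emph{revealed}. A probe of an edge in an
unrevealed link is a \emph{hit}, and reveals the link. A cluster query $(e,s)$ is
\emph{large} if $s\ge Km$. Let $\hat e$ be the outer edge whose chain contains $e$. A
large query reveals all links in the chains of the outer cluster
$X(\hat e,\lfloor s/(Km)\rfloor)$, and its answer lies within these chains. The answer to
any other cluster query lies within one gadget's cluster and depends only on that gadget's
instance.

Each link gives rise to two \emph{searches}, for the exit of one gadget and for the entry
of the next. Both run until the link is revealed. Fix a search, the instance and the
opposite end of its gadget, and all randomness outside that gadget. The strategy then
becomes one to which Lemma~\ref{lm:search} applies. So the expected number of hits is at
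most $2\lambda\expect[T]$, and the expected number of revealed links is at most
\[
2\lambda\expect[T]+\frac{(L'+1)\expect[T]}{Km}+O(\eps^2N)=O(\eps^2N).
\]
Here the last term on the left accounts for bad arrangements, and we used
$pT=O(BN/(\eps F))$. Stop the strategy as soon as $\eps N$ links are revealed. It still wins
with probability $q-O(\eps)$.

\smallskip
\emph{The cost of the gadgets.} A free gadget is \emph{untouched} until one of its links
is revealed. Let $T_1$ be the cost of the probes and non-large cluster queries made in
gadgets that are untouched at the time.

For a fixed free gadget, we obtain a strategy for its underlying instance as follows.
Sample its entry, its exit and everything outside it. Simulate its probes by
Corollary~\ref{cor:sim}. Answer a non-large cluster query of cost $s$ by one of cost
$\lfloor s/K\rfloor$, or with no query if $s<K$. Stop if the gadget is touched.

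If the original strategy wins and the gadget stays untouched, then no join leaves the
gadget, so all classes inside it are balanced. The classes of the simulation are unions of
these, so the simulation wins. In expectation only $O(\eps N)$ gadgets are touched. Summing
the hardness inequality over the free gadgets gives
\begin{equation}\label{eq:inner}
(1+O(\eps))\,\expect[T_1]\ge(q-\delta-O(\eps))\,BNn .
\end{equation}

\smallskip
\emph{Simulating the chains.} The unrevealed links cut the chains into \emph{segments}. A
chain is \emph{complete} if it is a single segment. Each other chain has two
\emph{anchored} segments, containing its head and its tail, and its remaining segments are
\emph{floating}. Suppose there are $u$ incomplete chains and $v$ floating segments. Whatever
the outer instance, the floating segments can be arranged in $u(u+1)\cdots(u+v-1)$ equally
likely ways. Hence the next link to be revealed is distributed as follows.
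\begin{itemize}
\item The successor of a floating segment is uniform among the other $v-1$ floating
segments and the $u$ anchored segments that contain tails.
\item The successor of an anchored segment that contains a head is each floating segment
with probability $1/(u+v-1)$. With the remaining probability $(u-1)/(u+v-1)$, the chain
becomes complete.
\end{itemize}
Predecessors are symmetric. Before each query we have $u\le Fm$ and $v\ge(1-\eps)N$.

This yields a strategy for the outer instance. It samples all gadgets, generates links by
the rule above when they are revealed, and probes an outer port only when a chain becomes
complete. For a large query it follows links until the chain of $e$ is complete, makes the
outer cluster query, and completes the chains in the answer. This costs at most $2s/(Km)$.

If the original strategy wins, so does this one. Indeed, merge the vertices of each
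segment, and also merge each class of the outer game. The resulting partition is coarser
than that of the original strategy, so its classes are balanced. Every gadget is balanced,
so the outer classes are balanced too.

Call a search \emph{active} while it is at the open end of an anchored segment, and let $H$
be the number of hits made by active searches. Only these hits can complete a chain, and
each does so with probability at most $1/((1-\eps)L)$. The hardness of the outer instance
gives
\begin{equation}\label{eq:outer}
\frac{\expect[H]}{(1-\eps)L}+\frac{2\expect[T]}{Km}\ge(q-\delta-O(\eps))\,Bn .
\end{equation}

\smallskip
\emph{The cost of the chains.} Let $T_2$ count the probes made in gadgets that have an
active search at the time. Such gadgets are not untouched free gadgets, so $T_1+T_2\le T$.
We claim that
\begin{equation}\label{eq:active}
\expect[H]\le\lambda\,\expect[T_2]+O(\eps\lambda)\,\expect[T].
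\end{equation}
We must show that probes made before a search becomes active are of little use. Define the
\emph{credit} of a running search as the maximum of
$\prob[\text{hit}]-\lambda\,\expect[\text{further probes}]$ over all ways to continue
probing its gadget. Here we condition on the gadget's instance, its opposite end, and the
edges and homes revealed in it. A finished search has credit zero. Credits lie in $[0,1]$.
The gadgets and the arrangement are independent, so information from outside a gadget does
not change this conditional distribution while the search runs. Thus $\expect[H]$ is at most
$\lambda\expect[T_2]$ plus the expected total credit of searches at the moments when they
become active.

Stop the strategy at any stopping time, append the best continuation, and apply
Lemma~\ref{lm:search}. This shows that the expected credit of a search at that time is at
most $\lambda$ times the expected number of probes so far in its gadget. So at any stopping
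time the expected sum of all credits is at most $2\lambda\expect[T]$. A search becomes
active in one of three ways.
\begin{itemize}
\item It is active from the start. Its credit is then zero.
\item A hit at the other end of its floating segment attaches that segment to an anchored
one. Each hit does this with probability at most $2\eps$, so these searches contribute at
most $4\eps\lambda\expect[T]$.
\item A hit by an active search attaches its floating segment. At the $j$-th such hit, each
floating segment is chosen with probability at most $2/N$, whatever the credits. This
contributes at most $4\lambda\expect[T]/N$ for each $j\le\eps N$.
\end{itemize}
This proves~(\ref{eq:active}).

Substitute~(\ref{eq:active}) into~(\ref{eq:outer}) and multiply by $L/p=N$. Since
$N/(Km)=L/\mu\le\eps$, we obtain
$\expect[T_2]+O(\eps)\expect[T]\ge(q-\delta-O(\eps))BNn$. Adding~(\ref{eq:inner}) and using
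$n'=(1+O(\eps))Nn$ gives $\expect[T]\ge(q-\delta-O(\eps))\,2Bn'$, as required.
\end{proofof}

\begin{lemma}\label{lm:family}
For every $i\ge1$ there is a $(2^i,1/4)$-hard distribution on $2^{O(i)}$-tame instances with
$2^{O(2^i)}$ edges and degree $2^{O(i^2)}$.
\end{lemma}
\begin{proof}
Two vertices with two parallel edges form a $2$-tame instance that is $(1,0)$-hard. Apply
Lemma~\ref{lm:double} repeatedly, using $\eps_0/2^j$ and the least allowed value $W_j$ in
step $j=0,1,\dots$. The increases in $\delta$ sum to $O(\eps_0)\le1/4$.

After $j$ steps we have $\log m_j\ge2^j$ and $\beta_j=O(4^j\log m_j)$, so $W_j=O(\log^6m_j)$.
Hence
\[
\log m_{j+1}\le2\log m_j+O(1+\log\log m_j)\le2\bigl(1+O(2^{-j/2})\bigr)\log m_j ,
\]
which gives $\log m_j=O(2^j)$. So $\beta_j$ and $W_j$ are $2^{O(j+1)}$, and the degree after
$i$ steps is $2\prod_{j<i}W_j^{18}=2^{O(i^2)}$.
\end{proof}

\head{Simple graphs of any large degree}
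Take an instance from Lemma~\ref{lm:family}, with $n_0$ vertices per side and degree $D$.
Since $D$ need not divide $d$, we first add edges. Choose the parameters of a wiring with
$\eps=\eps_0$ and the least allowed $W>2D$, and put $D'=KD=2^{O(i^2)}$. Let $\Gamma$ be the
union of two multigraphs.

The first repeats each edge of the instance $K$ times, and is $D'$-regular. The second is a
$(D'+1)$-regular wiring. In it, each cell receives $K$ ports at each end, and one more at an
end where it occupies the first port of the vertex. Let $\Delta(X)$ be the number of out-ports
minus the number of in-ports in the cells of a box $X$. A vertex contributes one extra port or
none. Unless it is a boundary vertex, this equals its degree in $X$ divided by $D$. These
fractions have the same sum on both sides, so $|\Delta(X)|\le2D$. We may therefore let a
non-root box export $\lceil c|X|/2^\ell\rceil+\Delta(X)$ out-ports and
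$\lceil c|X|/2^\ell\rceil$ in-ports. By Corollary~\ref{cor:sim}, probes of $\Gamma$ can be
simulated in the game at constant expected cost per probe.

Let $d\ge D'^2$. Give the ports of the second multigraph \emph{width} $g_2=d\bmod D'$, and
those of the first width $g_1=\lfloor d/D'\rfloor-g_2$. All widths lie in $[0,d/D']$, and at
each vertex they sum to $D'g_1+(D'+1)g_2=d$.

We define a simple graph $G^*$ by attaching a \emph{block} to each port of $\Gamma$. A block
has sides $P'\cup P''$ and $Q'\cup Q''$, with all four sets of size $d$. Between $P'$ and
$Q''$, and between $P''$ and $Q'$, it has a complete bipartite graph minus a fixed perfect
matching. Between $P''$ and $Q''$ it has a fixed perfect matching. Each vertex of $P'\cup Q'$
needs one more edge, which we call \emph{special}.

For an out-port of width $g$ at a vertex $u$, connect $u$ to $g$ fixed vertices of $Q'$. Choose
$g$ random vertices of $P'$ as \emph{terminals}, and match the rest of $P'$ to the rest of $Q'$
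uniformly at random. Treat in-ports symmetrically. Replace each edge of $\Gamma$ by a matching
of \emph{connectors} between the terminals of its two blocks. Finally, order every adjacency
array at random. The graph $G^*$ is simple and $d$-regular, with $n_1=\Theta(n_0D'd)$ vertices
per side.

\begin{lemma}\label{lm:simple}
If $i$ exceeds a suitable constant, then an algorithm that outputs a perfect matching of $G^*$
with probability at least $1/2$ reads $\Omega(2^in_1)$ array entries in expectation.
\end{lemma}
\begin{proof}
Blocks are balanced. So a perfect matching uses exactly one connector at a block if the block's
vertex of $\Gamma$ is matched into it, and none otherwise. The connectors used thus correspond
to a perfect matching of $\Gamma$. If the output has this form, let the algorithm go on to read
the whole array of one end of each claimed connector. This adds at most $n_0d$ reads. Let $T$ be
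the total number of reads.

We simulate the algorithm by sampling all blocks ourselves, and probing an edge of $\Gamma$ when
one of its connectors is first read. If the output is correct, the simulation has probed a
perfect matching of $\Gamma$, and so it wins the game.

Fix a block of width $g\ge1$ and everything outside it. Let $t$ count the reads in the block
until one of its connectors is read from either end. Each of the first $d/2$ new reads in an
array finds the special edge with conditional probability at most $2/d$. An array read more than
$d/2$ times yields just one special edge. So in expectation at most $4\expect[t]/d$ special edges
are found. Similarly, each of the first $d/2$ new special edges is a connector with conditional
probability at most $2g/d$, and Markov's inequality bounds the probability of finding more than
$d/2$ of them. A connector is therefore found from this block with probability at most
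$(4g/d)\cdot4\expect[t]/d\le16\expect[t]/(dD')$.

The simulation thus has expected cost $O(\expect[T]/(dD'))$. By Lemma~\ref{lm:family} this cost
is at least $2^in_0/4$. Hence $\expect[T]=\Omega(2^in_1)$, and the $n_0d$ added reads are
negligible.
\end{proof}

\begin{proofof}{Theorem~\ref{thm:lb}}
Choose the largest $i$ such that $D'^2\le d$ and $2n_1\le n$. Since $\log D'=O(i^2)$ and
$\log(n_1/d)=O(2^i)$, we have $2^i=\Omega(\min\{\log(2n/d),2^{\gamma\sqrt{\log d}}\})$ for some
constant $\gamma>0$. If there is no such $i$, or if it is too small for Lemma~\ref{lm:simple},
then the minimum is bounded, and writing the output already takes $\Omega(n)$ time.

Otherwise, let the input be the disjoint union of $t=\lfloor(n-d)/n_1\rfloor=\Omega(n/n_1)$
independent samples of $G^*$ and a fixed simple $d$-regular bipartite graph on the remaining
vertices. The latter exists because at least $d$ vertices remain on each side. With the other
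samples regarded as its own randomness, the algorithm is an algorithm for each single sample. By
Lemma~\ref{lm:simple} it reads $\Omega(t\,2^in_1)=\Omega(2^in)$ entries in expectation.
\end{proofof}

\begin{remark}
Theorem~\ref{thm:main} does not extend to multigraphs. Take $d=\sqrt n$ in Theorem~\ref{thm:lb}
and repeat every edge $\sqrt n$ times. The resulting $n$-regular multigraphs require
$\Omega(n\log n)$ expected time.
\end{remark}

\end{document}
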